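\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\numberwithin{equation}{section}

\def\lra{\longrightarrow}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[Greek letter families for $n<p<2n$]
{The $n$th Greek letter family does not exist for $n<p<2n$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The Greek letter elements $\alpha^{(n)}_t$ lie on the $n$-line of the
Adams-Novikov spectral sequence at a prime $p$.  For $n\leq4$ they are
known to be permanent cycles when $p>2n$.  We show that if $p\geq5$ and
$n<p<2n$, then $\alpha^{(n)}_n$ or $\alpha^{(n)}_{n-1}$ supports a nonzero
differential.  In particular, the $\delta$ family exists at a prime
$p\geq5$ if and only if $p\geq11$.  The differentials are detected by the
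centralizer of an element of order $p$ in the Morava stabilizer group of
height $p-1$.
\end{abstract}

\maketitle

\section{Introduction}

Fix a prime $p$, put $q=2p-2$, and write $H^{s,t}(M)$ for
$\Ext^{s,t}_{BP_*BP}(BP_*,M)$.  Thus $H^{*,*}(BP_*)$ is the $E_2$ term of
the Adams-Novikov spectral sequence (ANSS) for the $p$-local sphere.  Let
$v_0=p$ and $I_i=(v_0,\dots,v_{i-1})$, and let $\partial_i$ be the
connecting homomorphism of
\begin{equation}\label{eq:ses}
0\lra BP_*/I_i\overset{v_i}{\lra}BP_*/I_i\lra BP_*/I_{i+1}\lra0.
\end{equation}
Miller, Ravenel, and Wilson~\cite{mrw} defined the Greek letter elements
\begin{equation*}
\alpha^{(n)}_t=\partial_0\partial_1\cdots\partial_{n-1}(v_n^t)\in H^n(BP_*),
\qquad t\geq1.
\end{equation*}
For $n=1,2,3,4$ these are called $\alpha_t$, $\beta_t$, $\gamma_t$,
$\delta_t$.  We say that the {\bf $n$th family exists} if
$\alpha^{(n)}_t$ is a permanent cycle for every $t\geq1$.  The problem is to
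decide for which $n$ and $p$ this happens.

The family exists whenever the Smith-Toda complex $V(n-1)$ exists and has a
self map inducing multiplication by $v_n$.  Such maps were found by
Adams~\cite{adams} for $n=1$ and $p\geq3$, by Smith~\cite{smith} for $n=2$
and $p\geq5$, and by Toda~\cite{toda} for $n=3$ and $p\geq7$.  This year
Angeltveit~\cite{angeltveit}, improving a result of OpenAI for $p=1009$,
found one for $n=4$ and $p\geq11$.  In all four cases the condition on the
prime is $p>2n$.  For general $n$, a complex $V(n)$ is constructed
in~\cite{openai} at some prime depending on~$n$.

In the other direction, $\alpha_3$ supports a differential at $p=2$ and
$\beta_4$ supports one at $p=3$ (see~\cite[\S6]{goerss}), and
Ravenel~\cite[\S7.6]{green} showed that $d_{33}(\gamma_3)\neq0$ at $p=5$.
Hu and Kriz~\cite{hukriz} obtained restrictions at $p=2$ on Greek letter
elements in the geometric chromatic spectral sequence.  For $p\geq7$,
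Nave~\cite{nave} proved that $V((p+1)/2)$ does not exist.  This leaves the
problem open, because a Greek letter element can survive in the absence of a
self map, as $\beta_2$ does at $p=3$.  Our main result is

\begin{theorem}\label{thm:main}
If $p\geq5$ and $n<p<2n$, then the $n$th family does not exist.  More
precisely:
\begin{enumerate}
\item[(a)] If $(p+1)/2\leq n\leq p-2$, then $d_r(\alpha^{(n)}_n)\neq0$ for
some $r\leq2(p-1)^2+1$.
\item[(b)] If $(p+3)/2\leq n\leq p-1$, then
$d_{2p-1}(\alpha^{(n)}_{n-1})\neq0$.
\end{enumerate}
\end{theorem}

For $p=5$, part (a) recovers the failure of $\gamma_3$.  The next cases are
$\delta_3$ at $p=5$ and $\delta_4$ at $p=7$.  Together with Angeltveit's
self map and the geometric boundary theorem~\cite[2.3.4]{green}, they give

\begin{corollary}\label{cor:delta}
Let $p\geq5$.  The $\delta$ family exists if and only if $p\geq11$.
\end{corollary}

So the bound $p<2n$ is sharp for $n\leq4$.  We do not know whether it is
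sharp for $n\geq5$, and we say nothing about the primes $p\leq n$.

The proof also shows that the elements in (a) cannot be repaired by adding
terms of higher Adams filtration.  In addition, it extends Ravenel's
theorem~\cite{arf} on the elements $\beta_{p^j/p^j}$ to all heights less
than $p$.  Let $\theta_{n,j}\in H^n(BP_*)$ be the divided Greek letter
element obtained from $v_n^{(n-1)p^j}$ using the connecting homomorphisms of
the invariant sequence $(p,v_1^{p^j},\dots,v_{n-1}^{p^j})$.  For example,
$\theta_{2,j}=\beta_{p^j/p^j}$ and $\theta_{3,j}=\gamma_{2p^j/p^j,p^j}$.

\begin{theorem}\label{thm:more}
Let $p\geq5$.
\begin{enumerate}
\item[(a)] If $(p+1)/2\leq n\leq p-2$, then the Thom reduction of
$\alpha^{(n)}_n$ supports a nonzero differential in the mod~$p$ Adams
spectral sequence.
\item[(b)] If $2\leq n\leq p-1$ and $j\geq1$, then
$d_{2p-1}(\theta_{n,j})\neq0$ in the ANSS.
\end{enumerate}
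\end{theorem}

The idea of detecting ANSS differentials on a subgroup $C_p$ of order $p$ in
the stabilizer group of height $p-1$ is due to Ravenel~\cite{arf}.  We use
the homotopy fixed point spectral sequence for $C_p$, which was computed by
Hopkins and Miller and first published in~\cite{nave}.  Finite subgroups are
not enough, however: for $3\leq n\leq p-3$, the element $\alpha^{(n)}_n$
restricts to zero on $C_p$.  We therefore enlarge $C_p$ to a subgroup
$\Gamma\cong C_p\times\mathbb Z^{p-3}$ of its centralizer.  The Farrell-Tate
cohomology of the normalizer of $C_p$ was found by Symonds~\cite{symonds},
and its differentials by Bobkova, Lachmann, Li, Lima, Stojanoska, and
Zhang~\cite{blllsz}.  In Section~2 we derive the variant of their results
that we need.  The new step, in Section~3, is to identify the restriction of
$\alpha^{(n)}_n$ to $\Gamma$ with an explicit determinant cocycle and to
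compute one of its coefficients.

\section{Preliminaries}

From now on $p\geq5$, $h=p-1$, and $k=\mathbb F_{p^h}$.  The symbol $\doteq$
means equality up to a factor in $k^\times$.  A class of internal degree
$qw$ is said to have {\bf weight} $w$.

Let $E$ be Morava $E$-theory for the Honda formal group law of height $h$
over $k$, so that
\begin{equation*}
E_*=W(k)[[u_1,\dots,u_{h-1}]][u^{\pm1}],\qquad E_*/I_h=k[u^{\pm1}].
\end{equation*}
The endomorphism ring $\mathcal O$ of the formal group law is generated over
$W(k)$ by an element $S$ with $S^h=p$ and $Sa=a^pS$ for Teichm\"uller lifts
$a$.  The group $\mathcal O^\times$ acts on $E$ by $E_\infty$ ring
maps~\cite{gh}.  For any subgroup $G$, regarded as discrete, there is a
multiplicative map from the ANSS to the homotopy fixed point spectral
sequence
\begin{equation}\label{eq:hfpss}
H^s(G;E_t)\Longrightarrow\pi_{t-s}E^{hG}.
\end{equation}
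On $E_2$ terms it comes from a map of the cobar complex to the cochain
complex of $G$, and so it commutes with the $\partial_i$.  An element
$g\in1+S\mathcal O$ acts trivially on $k[u^{\pm1}]$.  If we reduce mod~$I_h$
and set $u=1$, then $t_i\in BP_*BP$ becomes the function on $1+S\mathcal O$
determined by the Teichm\"uller expansion $g=\sum t_i(g)S^i$.  (See
\cite[Chapter~6]{green} and~\cite[\S2]{nave}.  Some conventions replace $g$
by $g^{-1}$.  Our groups are abelian, so this affects only signs.)

The ring $\mathcal O$ contains a primitive $p$th root of unity $\zeta$.  Let
$C_p=\langle\zeta\rangle$, and let $\alpha$ and $\beta$ denote the images of
$\alpha_1$ and $\beta_1$ in~\eqref{eq:hfpss}.  They are permanent cycles of
weights $1$ and $p$.  We quote the following from \cite[\S2]{nave} and
\cite[Proposition~2.6, Lemma~2.8]{hms}.

\begin{theorem}[Hopkins-Miller]\label{thm:hm}
The Tate cohomology of $C_p$ is
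\begin{equation*}
\hat H^*(C_p;E_*)=k[\beta^{\pm1},D^{\pm1}]\otimes\Lambda(\alpha),
\qquad D\in\hat H^0(C_p;E_{2p}).
\end{equation*}
In the spectral sequence~\eqref{eq:hfpss} for $C_p$ with $\beta$ inverted,
$D^p$ is a permanent cycle, and the differentials are generated by
\begin{equation*}
d_{2p-1}(D)\doteq\alpha\beta^hD^{1-h^2},\qquad
d_{2h^2+1}(\alpha D^{h^3})\doteq\beta^{h^2+1}.
\end{equation*}
\end{theorem}

Put $\pi=\sum_{i=1}^{p-1}(-1)^{i-1}(\zeta-1)^i/i$.  This is a uniformizer of
both $\mathbb Z_p[\zeta]$ and $\mathcal O$.  We have
$\mathbb Z_p[\zeta]/p=\mathbb F_p[\pi]/(\pi^h)$, and in this ring
$\zeta=\exp(\pi)$.  Let
\begin{equation*}
\Gamma=\langle\zeta,z_2,\dots,z_{p-2}\rangle\cong C_p\times\mathbb Z^{p-3},
\qquad z_j=1+\pi^j.
\end{equation*}
Let $a_1\in H^1(\Gamma;\mathbb F_p)$ be dual to $\zeta$, let
$x\in H^2(\Gamma;\mathbb Z)$ be its Bockstein, and for $j\geq2$ let
$a_j\in H^1(\Gamma;\mathbb Z)$ be dual to $z_j$.  For
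$J\subset\{2,\dots,p-2\}$, put $a_J=\prod_{j\in J}a_j$.  The monomials
$x^ia_J$ and $a_1x^ia_J$ form a basis of $H^*(\Gamma;k)$.  We say that a
monomial {\bf occurs} in a class if its coefficient is nonzero.

Write $\hat H^*(\Gamma;-)=x^{-1}H^*(\Gamma;-)$.  This agrees with
$H^*(\Gamma;-)$ in degrees greater than $p-3$, and $H^*(\Gamma;k)$ embeds in
$\hat H^*(\Gamma;k)$.  We write $\rho$ for any of the maps to
$\hat H^*(\Gamma;k)$ obtained by restricting to $\Gamma$, reducing
mod~$I_h$, and setting $u=1$.

Modulo $I_2$ and up to sign, $\alpha_1$ is represented by $t_1$, and
$\beta_{p^j/p^j}$ by
\begin{equation*}
\sum_{i=1}^{p-1}\frac1p\binom pi\,t_1^{ip^j}\otimes t_1^{(p-i)p^j}.
\end{equation*}
Since $t_1(\zeta)\neq0$ and $t_1(z_j)=0$, it follows that
\begin{equation}\label{eq:basic}
\rho(\alpha_1)\doteq a_1,\qquad\rho(\beta_1)\doteq\rho(\beta_{p/p})\doteq x.
\end{equation}

\begin{lemma}\label{lem:tate}
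We have
\begin{equation*}
\bigoplus_w\hat H^*(\Gamma;E_{qw})=
k[\beta^{\pm1},x^{\pm1}]\otimes\Lambda(\alpha,a_2,\dots,a_{p-2}),
\end{equation*}
and $\rho$ is injective in each weight.
\end{lemma}

\begin{proof}
Since $px=0$, the left side is a $k$-algebra.  On $C_p$ we have
$x\doteq\beta D^{-h}$ for degree reasons.  So the part of
$\hat H^*(C_p;E_*)$ in internal degrees divisible by $q$ is
$k[\beta^{\pm1},x^{\pm1}]\otimes\Lambda(\alpha)$.  The classes $\alpha$,
$\beta$, $x$ extend to $\Gamma$.  Hence $\mathbb Z^{p-3}$ acts trivially on
this ring, and the Lyndon-Hochschild-Serre spectral sequence, with $x$
inverted, collapses.  This proves the first claim.  The second follows
from~\eqref{eq:basic}, since the weight of a monomial determines the
exponents of $\alpha$ and $\beta$ in it.
\end{proof}

\begin{lemma}\label{lem:bockstein}
Suppose the weight of $c\in H^*(BP_*/p)$ is divisible by $p$.  If
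$a_1x^ia_J$ occurs in $\rho(c)$, then $x^{i+1}a_J$ occurs in
$\rho(\partial_0c)$.
\end{lemma}

\begin{proof}
We pass to $\hat H^*(\Gamma;-)$ and put $y=\partial_0c$.  Since
$\partial_0(a_1x^{-1}y)=y$, we have $c=y'+a_1x^{-1}y$, where $y'$ is the
reduction of a class in $\hat H^*(\Gamma;E_*)$.  The weights of $y$ and $y'$
are divisible by $p$.  By Lemma~\ref{lem:tate} and~\eqref{eq:basic}, neither
$\rho(y)$ nor $\rho(y')$ involves $a_1$, and the result follows.
\end{proof}

We can now give the test that we will apply to the Greek letter elements.

\begin{proposition}\label{prop:test}
Let $y\in H^{s,qw}(BP_*)$.
\begin{enumerate}
\item[(a)] If $w=pl$ and some $x^ia_J$ with $i\not\equiv l$ mod~$p$ occurs
in $\rho(y)$, then $d_{2p-1}(y)\neq0$.
\item[(b)] If $w=pl+1$ and some $a_1x^ia_J$ with $i\equiv l-1$ mod~$p$
occurs in $\rho(y)$, then $d_r(y)\neq0$ for some $r\leq2h^2+1$.
\end{enumerate}
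\end{proposition}

\begin{proof}
Take $G=\Gamma\times\mathbb F_p^\times$ in~\eqref{eq:hfpss} and invert
$\beta$.  The central factor $\mathbb F_p^\times$ selects the internal
degrees divisible by $q$, so the $E_2$ term is the ring of
Lemma~\ref{lem:tate}.  The only possible differentials are the $d_{rq+1}$,
and $d_{rq+1}$ raises weight by $r$.  They are $k$-linear because every
element of $k$ is a $p$th power.  For $j\geq2$ the class $a_j$ is a permanent
cycle, as it comes from a map $B\Gamma\to S^1$.

By~\eqref{eq:basic} and the injectivity of $\rho$, the image of
$\beta_{p/p}$ is a nonzero multiple of $\beta^px^{1-p}$.  Toda's
differential $d_{2p-1}(\beta_{p/p})\doteq\alpha_1\beta_1^p$
\cite[\S4.4]{green} therefore gives
\begin{equation*}
d_{2p-1}(x)\doteq\alpha x^p.
\end{equation*}
In case (a), the image of $y$ contains the monomial $\beta^lx^{i-l}a_J$.
Since $p\nmid i-l$, it is not a $d_{2p-1}$-cycle.

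The next page is
\begin{equation*}
E_{2p}=R\{1,\alpha x^{-1}\},\qquad
R=k[\beta^{\pm1},x^{\pm p}]\otimes\Lambda(a_2,\dots,a_{p-2}).
\end{equation*}
It lies in weights congruent to $0$ or $1$ mod~$p$.  Hence $d_{rq+1}=0$ for
$2\leq r\leq p-2$, and $d_{hq+1}=d_{2h^2+1}$ vanishes on $R$.  On $C_p$ we
have $\alpha x^{-1}\doteq\alpha\beta^{-1}D^h$, and $h\equiv h^3$ mod~$p$.
So by Theorem~\ref{thm:hm}, the element $d_{2h^2+1}(\alpha x^{-1})\in R$ has
nonzero restriction to $C_p$.  Being homogeneous, it is a unit.  Thus
$d_{2h^2+1}$ is injective on $R\cdot\alpha x^{-1}$.  In case (b), the image
of $y$ is a multiple of $\alpha$ containing the monomial
$\alpha\beta^lx^{i-l}a_J$, with $i-l\equiv-1$ mod~$p$.  It therefore
represents a nonzero element of $R\cdot\alpha x^{-1}$, which proves~(b).
\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:more}}

Let $1\leq m\leq p-2$ and put
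\begin{equation*}
c_m=\partial_1\cdots\partial_m(v_{m+1}^m)\in H^m(BP_*/p),
\end{equation*}
so that $\alpha^{(m+1)}_m=\partial_0c_m$.  The weight of $\alpha^{(m)}_m$ is
\begin{equation}\label{eq:weight}
w_m=\sum_{i=0}^{m-1}\frac{p^m-p^i}{p-1}=1+2p+3p^2+\dots+mp^{m-1},
\end{equation}
and the weight of $c_m$ is $pw_m$.  We will show that $\rho$ carries both of
these classes to nonzero multiples of a single class $e_m$, and then find
two monomials which occur in $e_m$.

To define $e_m$, map $\Gamma$ to the units of the ring
$A_m=\mathbb F_p[\pi]/(\pi^{m+1})$.  Multiplication by an element of
$\Gamma$ has determinant $1$ on $A_m$, so
$(g_0,\dots,g_m)\mapsto\det(g_0,\dots,g_m)$ is a homogeneous cochain.  Its
inhomogeneous form is
\begin{equation}\label{eq:det}
e_m[g_1|\cdots|g_m]=
\det\bigl(g_1-1,\ g_1(g_2-1),\ \dots,\ g_1\cdots g_{m-1}(g_m-1)\bigr),
\end{equation}
where the determinant is now taken in $\pi A_m$ with respect to the basis
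$\pi,\dots,\pi^m$.

We first describe $e_m$ by connecting homomorphisms.  Let
$I=(p,v_1,v_2,\dots)$ and $P=BP_*BP/I=\mathbb F_p[t_1,t_2,\dots]$.  Let $Q$
be the $P$-comodule with basis $y_0,\dots,y_m$ and coaction
\begin{equation*}
y_j\longmapsto\sum_{i=0}^jy_i\otimes t_{j-i}^{p^i}.
\end{equation*}
Put $Q_i=Q/(y_0,\dots,y_{i-1})$.  There are short exact sequences
\begin{equation}\label{eq:sym}
0\lra\Sym^iQ_i\overset{y_i}{\lra}\Sym^{i+1}Q_i\lra\Sym^{i+1}Q_{i+1}\lra0.
\end{equation}
Applying their connecting homomorphisms, for $i=m-1,\dots,0$, to the
primitive $y_m^m\in\Sym^mQ_m$, we obtain a class
$\epsilon_m\in\Ext^m_P(\mathbb F_p,\mathbb F_p)$.  Its construction involves
only $t_1,\dots,t_m$.  Since $m<h$, these functions define a homomorphism
from $\Gamma$ to the group of $k$-points of the Hopf algebra
$\mathbb F_p[t_1,\dots,t_m]$.  Hence we may restrict $Q$ and $\epsilon_m$ to
$\Gamma$.

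\begin{lemma}\label{lem:det}
The cochain $e_m$ is a cocycle, and the restriction of $\epsilon_m$ to
$\Gamma$ is a nonzero multiple of its class.
\end{lemma}

\begin{proof}
The ring $\mathcal O/S^{m+1}$ is a left $k$-vector space with basis
$1,S,\dots,S^m$, and $S^ig=\sum_lt_l(g)^{p^i}S^{i+l}$.  So the
$\Gamma$-module $k\otimes Q$ is its dual, with $y_j$ dual to $S^j$.  Another
basis is $1,\pi,\dots,\pi^m$, and the change of basis is triangular.  The
pairing which takes the coefficient of $\pi^m$ in a product makes $A_m$
self-dual.  Therefore, after a triangular change of basis, we may identify
$k\otimes Q$ with $k\otimes A_m$ in such a way that $y_j=\pi^{m-j}$.  This
change multiplies $y_i\in Q_i$ by a nonzero scalar, and so does the same to
the restriction of $\epsilon_m$.

We compute with homogeneous cochains.  Write $\xi_j=g_jy_m$, let $h_i$
denote the complete symmetric polynomial of degree $i$, and let $\det_i$ be
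the determinant on $k\otimes Q_i$ in the basis $y_i,\dots,y_m$.  Define an
equivariant cochain with values in $k\otimes\Sym^iQ_i$ by
\begin{equation*}
F_i(g_0,\dots,g_{m-i})=
\det\nolimits_i(\xi_0,\dots,\xi_{m-i})\,h_i(\xi_0,\dots,\xi_{m-i}).
\end{equation*}
Then $F_m=y_m^m$ and $F_0=\pm e_m$.  The formula for $F_{i+1}$ also defines
a lift $\tilde F_{i+1}$ with values in $k\otimes\Sym^{i+1}Q_i$.

Let $\xi=(\xi_0,\dots,\xi_{m-i})$, let $\xi^{(j)}$ be this list with $\xi_j$
omitted, and put $M_j=(-1)^j\det_{i+1}(\xi^{(j)})$.  Laplace expansion gives
$\sum_jM_j\xi_j=\det_i(\xi)\,y_i$ in $k\otimes Q_i$.  Taking the coefficient
of $y_m$ gives $\sum_jM_j=0$.  Since
$h_{i+1}(\xi^{(j)})=h_{i+1}(\xi)-\xi_jh_i(\xi)$, we find
\begin{equation*}
d\tilde F_{i+1}=\sum_jM_j\,h_{i+1}(\xi^{(j)})=-y_iF_i.
\end{equation*}
By downward induction on $i$, each $F_i$ is a cocycle, and the connecting
homomorphism of~\eqref{eq:sym} sends the class of $F_{i+1}$ to that of
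$-F_i$.
\end{proof}

\begin{lemma}\label{lem:reduce}
For $1\leq m\leq p-2$, we have
$\rho(\alpha^{(m)}_m)\doteq\rho(c_m)\doteq e_m$.
\end{lemma}

\begin{proof}
In the cobar complex of $P$, put $f_m=y_m^m$ and $f_i=y_i^{-1}d(f_{i+1})$,
where $d$ is computed mod~$(y_0,\dots,y_{i-1})$.  Then $f_i$ is homogeneous
of degree $i$ in the $y$'s, and $f_0$ represents $\epsilon_m$.

The structure formulae for $BP_*BP$ \cite[\S\S4.3, 4.4]{green} give
\begin{align}
\eta_R(v_j)&\equiv\sum_{i=0}^jv_it_{j-i}^{p^i}\mod I^2,\label{eq:eta}\\
\Delta(t_j)&\equiv\sum_{i=0}^jt_i\otimes t_{j-i}^{p^i}\mod I.\label{eq:delta}
\end{align}
Compute $\partial_i\cdots\partial_{m-1}(v_m^m)$ in the cobar complex of
$BP_*/I_i$ by the same procedure.  The differential preserves the $I$-adic
filtration, and division by $v_i$ lowers it by one.  So by downward
induction this class has a representative which is congruent mod~$I^{i+1}$
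to the result of substituting $y_j=v_j$ in $f_i$.  For $i=0$, we see that
$\alpha^{(m)}_m$ is represented by $f_0$ mod~$I$.  Its internal degree is at
most $m|v_m|<|v_h|$, and in these degrees $I$ agrees with $I_h$.  Now apply
Lemma~\ref{lem:det}.

For $c_m$ we work mod~$p$.  We need more precision, because $v_h$ appears
when $m=h-1$.  The right unit satisfies
\begin{equation*}
\sum\nolimits^Ft_i\,\eta_R(v_j)^{p^i}\equiv\sum\nolimits^Fv_i\,t_j^{p^i}
\mod p
\end{equation*}
\cite[\S4.3]{green}.  Every summand lies in $I$, and the $p$-typical formal
group law $F$ is additive modulo terms of degree at least $p$.
Hence~\eqref{eq:eta} holds mod~$(p)+I^p$.  So does the $p$th power
of~\eqref{eq:delta}.

Let $f_i'$ be obtained from $f_i$ by the substitutions $y_j\mapsto v_{j+1}$
and $t_j\mapsto t_j^p$.  By the congruences just noted,
$d(f'_{i+1})\equiv v_{i+1}f_i'$ mod~$I_{i+1}+I^{i+p}$.  The same induction
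as before shows that $\partial_{i+1}\cdots\partial_m(v_{m+1}^m)$ has a
representative congruent to $f_i'$ mod~$I^{i+p-1}$.  Thus $c_m$ is
represented by $f_0'$ mod~$I^{p-1}$.  Its internal degree is less than
$(p-1)|v_h|$, and in these degrees $I^{p-1}$ is contained in $I_h$.  So
$\rho(c_m)$ is obtained from the restriction of $\epsilon_m$ by applying the
Frobenius of $k$ to the coefficients.  Since $e_m$ is defined over
$\mathbb F_p$, we get $\rho(c_m)\doteq e_m$.
\end{proof}

The bound $p<2n$ comes from the next result.

\begin{proposition}\label{prop:coefficient}
Let $1\leq m\leq p-2$ and $\mu=(p+1)/2$.
\begin{enumerate}
\item[(a)] The monomial $a_1a_2\cdots a_m$ occurs in $e_m$.
\item[(b)] If $m\geq\mu$, then $a_1xa_J$ occurs in $e_m$, where
$J=\{2,\dots,m\}\setminus\{\mu-1,\mu\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
We evaluate $e_m$ on cycles in the normalized bar complex of $\Gamma$, with
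shuffle product $*$.  The groups $H_1(C_p;\mathbb F_p)$ and
$H_3(C_p;\mathbb F_p)$ are generated by
\begin{equation*}
[\zeta]\qquad\text{and}\qquad\sigma=\sum_{r=0}^{p-1}[\zeta|\zeta^r|\zeta].
\end{equation*}
By the K\"unneth theorem, we must show that $e_m$ is nonzero on
$[\zeta]*[z_2]*\dots*[z_m]$ for (a), and on the product of $\sigma$ with the
$[z_j]$, $j\in J$, for (b).

For $m\geq2$, the element $z_m$ acts trivially on $\pi A_m$, and the column
that it contributes to~\eqref{eq:det} is always $\pi^m$.  Moving this column
to the end cancels the sign of the shuffle.  So for any $(m-1)$-chain
$\tau$,
\begin{equation*}
e_m(\tau*[z_m])=m\,e_{m-1}(\tau).
\end{equation*}
Since $e_1[\zeta]=1$, this proves (a).  It also reduces (b) to showing that
\begin{equation*}
N=e_\mu(\sigma*[z_2]*\dots*[z_{\mu-2}])
\end{equation*}
is nonzero.  (When $p=5$ there are no factors $[z_j]$.)  We will prove that
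$N=(\mu-1)!$ in $\mathbb F_p$.

\smallskip
{\bf Step 1:} Reduction to leading terms.  Introduce variables
$r,s,s_2,\dots,s_{\mu-2}$, where $r$ and $s$ have degree $1$ and $s_j$ has
degree $j$.  In each shuffle of $[\zeta|\zeta^r|\zeta]$ with the $[z_j]$,
replace the two outer entries $\zeta$ by $\exp(s\pi)$, the middle entry by
$\exp(r\pi)$, and $z_j$ by $1+s_j\pi^j$.  The determinant~\eqref{eq:det}
becomes a homogeneous polynomial of degree $\mu(\mu+1)/2$ which is divisible
by $s^2s_2\cdots s_{\mu-2}$.  The quotient has degree
\begin{equation*}
\frac{\mu(\mu+1)}2-1-\frac{(\mu-2)(\mu-1)}2=2\mu-2=p-1.
\end{equation*}
To obtain $N$, we set $s=s_j=1$ and sum over the shuffles and over
$r\in\mathbb F_p$.  The sum of $r^i$ over $\mathbb F_p$ is $0$ for
$0\leq i<p-1$ and is $-1$ for $i=p-1$.  Hence $N=-C$, where $C$ is the total
coefficient of $r^{p-1}s^2s_2\cdots s_{\mu-2}$.

Put $g=\exp(\pi)$.  Given a shuffle, let $T\subset\{2,\dots,\mu-2\}$ be the
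set of $j$ for which $z_j$ follows the middle entry.  Put $b_j=1$ for
$j\in T$ and $b_j=0$ otherwise.  There are $(|T|+1)!\,(\mu-2-|T|)!$ shuffles
with a given $T$.  Reordering the columns cancels the sign of the shuffle,
and we find
\begin{equation}\label{eq:C}
C=\sum_T(|T|+1)!\,(\mu-2-|T|)!\,
\det(\pi,\ g-1,\ g\pi,\ g^{b_2}\pi^2,\dots,g^{b_{\mu-2}}\pi^{\mu-2}).
\end{equation}
Since $\mu<p$, this expression makes sense over $\mathbb Z_{(p)}$.  We now
compute it as a real number, working in $\mathbb R[\pi]/(\pi^{\mu+1})$.

\smallskip
{\bf Step 2:} An integral formula.  We have
\begin{equation*}
(|T|+1)!\,(\mu-2-|T|)!=
\mu!\int_0^1\lambda^{|T|+1}(1-\lambda)^{\mu-2-|T|}\,d\lambda.
\end{equation*}
With $f=1+\lambda(g-1)$, multilinearity turns~\eqref{eq:C} into
\begin{equation*}
C=\mu!\int_0^1\lambda(1-\lambda)
\det(\pi,\ g-1,\ g\pi,\ f\pi^2,\dots,f\pi^{\mu-2})\,d\lambda.
\end{equation*}
By column operations we may replace $g\pi$ by $(g-1)\pi$, and then $\pi$ by
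$f\pi$.  Next multiply every column by $f^{-1}$, an operation of determinant
$1$.  Writing $\phi=(g-1)/f=\sum_i\phi_i\pi^i$, we are left with
$\det(\pi,\phi,\pi\phi,\pi^2,\dots,\pi^{\mu-2})$.  Therefore
\begin{equation}\label{eq:integral}
C=\mu!\int_0^1\lambda(1-\lambda)
\bigl(\phi_{\mu-1}^2-\phi_\mu\phi_{\mu-2}\bigr)\,d\lambda.
\end{equation}

\smallskip
{\bf Step 3:} Evaluation mod~$p$.  Substitute $\lambda=L(\xi)$, where
$L(\xi)=e^\xi/(1+e^\xi)$ for real $\xi$.  Then $L'=\lambda(1-\lambda)$, and
the Taylor series of $L$ at $\xi$ is
\begin{equation*}
L(\xi+\pi)=\lambda g/f=\lambda+\lambda(1-\lambda)\phi.
\end{equation*}
So $\phi_i=L^{(i)}/(i!\,L')$ for $i\geq1$, and~\eqref{eq:integral} becomes
\begin{equation*}
C=\mu!\int_{-\infty}^\infty\left(\frac{(L^{(\mu-1)})^2}{((\mu-1)!)^2}
-\frac{L^{(\mu)}L^{(\mu-2)}}{\mu!\,(\mu-2)!}\right)d\xi.
\end{equation*}
Integrate the second term by parts.  There are no boundary terms, since
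$\mu\geq3$ and the derivatives of $L$ vanish at $\pm\infty$.  We get
\begin{equation*}
C=\frac{2\mu-1}{(\mu-1)!}\int_{-\infty}^\infty(L^{(\mu-1)})^2\,d\xi
=\frac{p}{(\mu-1)!}\int_0^1
\frac{(L^{(\mu-1)})^2}{\lambda(1-\lambda)}\,d\lambda.
\end{equation*}
By induction on $i\geq1$, $L^{(i)}$ is an integer polynomial in $\lambda$
which is divisible by $\lambda(1-\lambda)$ and has leading term
$(-1)^ii!\,\lambda^{i+1}$.  So the last integrand is an integer polynomial
with leading term $-((\mu-1)!)^2\lambda^{p-1}$.  Its lower terms integrate
to elements of $\mathbb Z_{(p)}$.  Hence $C\equiv-(\mu-1)!$ mod~$p$, and
$N=(\mu-1)!$ as claimed.
\end{proof}

The degree count in Step~1 also explains why $C_p$ is not enough.  Let
$3\leq m\leq p-3$.  If $m$ is even, then $H^m(C_p;E_{qw_m})=0$ by
Theorem~\ref{thm:hm}.  If $m$ is odd, then $H_m(C_p;\mathbb F_p)$ is
generated by $\sum[\zeta|\zeta^{r_1}|\zeta|\zeta^{r_2}|\cdots|\zeta]$.  For
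$e_m$ to be nonzero on this cycle we would need
$m(m+1)\geq(m+1)+(p-1)(m-1)$, that is, $m\geq p-2$.  As $\rho$ is injective
on $H^m(C_p;E_{qw_m})$, the element $\alpha^{(m)}_m$ restricts to zero in
both cases.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose $(p+1)/2\leq n\leq p-2$.  By~\eqref{eq:weight}, $\alpha^{(n)}_n$ has
weight $pl+1$ with $l\equiv2$ mod~$p$.  By Lemma~\ref{lem:reduce} and
Proposition~\ref{prop:coefficient}(b), a monomial $a_1xa_J$ occurs in
$\rho(\alpha^{(n)}_n)$.  Proposition~\ref{prop:test}(b), with $i=1$, now
gives (a).

Suppose $(p+3)/2\leq n\leq p-1$, and put $m=n-1$.  The same two results show
that a monomial $a_1xa_J$ occurs in $\rho(c_m)$.  By
Lemma~\ref{lem:bockstein}, $x^2a_J$ occurs in $\rho(\alpha^{(n)}_{n-1})$.
The weight of $\alpha^{(n)}_{n-1}$ is $pl$ with $l=w_m\equiv1$ mod~$p$.
Proposition~\ref{prop:test}(a), with $i=2$, gives (b).  Since $p\geq5$, the
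two ranges together contain every $n$ with $n<p<2n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:more}]
(a) Let $\mathcal A$ be the Steenrod algebra.  The Thom reduction is the
composite
\begin{equation*}
\Phi:H^*(BP_*)\lra\Ext_P(\mathbb F_p,\mathbb F_p)
\lra\Ext_{\mathcal A}(\mathbb F_p,\mathbb F_p).
\end{equation*}
The second map is injective, because $P$ is a retract of the dual Steenrod
algebra as a Hopf algebra.  By the Cartan-Eilenberg spectral sequence
\cite[\S4.4]{green}, $\Ext_{\mathcal A}^{s,t}(\mathbb F_p,\mathbb F_p)=0$
unless $t$ is congruent mod~$q$ to one of $0,\dots,s$.  Since $n<q$, no
nonzero Adams differential lands in bidegree $(n,qw_n)$.  Moreover
$qw_n<|v_h|$, so in this bidegree $\rho(y)$ is determined by $\Phi(y)$.  In
particular $\Phi(\alpha^{(n)}_n)\neq0$.

Suppose $\Phi(\alpha^{(n)}_n)$ is a permanent cycle.  It then detects an
element of Adams filtration exactly $n$ in the stem $qw_n-n$.  The
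Adams-Novikov filtration of this element is at most $n$ and is congruent to
$n$ mod~$q$, so it equals $n$.  Thus there is a permanent cycle
$y\in H^{n,qw_n}(BP_*)$ with $\Phi(y)=\Phi(\alpha^{(n)}_n)$.  But then
$\rho(y)\doteq e_n$, which contradicts Propositions~\ref{prop:test}(b)
and~\ref{prop:coefficient}(b).

(b) Put $m=n-1$.  The unnormalized cobar complex of $BP_*/p$ is a
cosimplicial commutative $\mathbb F_p$-algebra.  Its $p^j$th power map
$\varphi$ sends $v_i$ to $v_i^{p^j}$, and so carries the connecting
homomorphisms for $(v_1,\dots,v_m)$ to those for
$(v_1^{p^j},\dots,v_m^{p^j})$.  Hence $\theta_{n,j}=\partial_0\varphi(c_m)$.
Under $\rho$, the map $\varphi$ corresponds to a power of the Frobenius of
$k$, so $\rho(\varphi(c_m))\doteq e_m$ by Lemma~\ref{lem:reduce}.  By
Proposition~\ref{prop:coefficient}(a) and Lemma~\ref{lem:bockstein}, the
monomial $xa_2\cdots a_m$ occurs in $\rho(\theta_{n,j})$.  The weight of
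$\theta_{n,j}$ is $pl$ with $l=p^jw_m\equiv0$ mod~$p$, so
Proposition~\ref{prop:test}(a) applies with $i=1$.
\end{proof}

\end{document}
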